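\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\begin{document}

\begin{center}
{\LARGE\bf Simplices generating\\[2pt] Coxeter groups or arithmetic groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\parbox{10.5cm}{\small
{\bf Abstract.}
A simplex with dihedral angles $\frac{\pi}{2}$, $\frac{\pi}{3}$, $\frac{2\pi}{3}$
generates a discrete reflection group, whatever the signature of the
ambient quadratic space. We prove that for an indecomposable simplex there
are only two possibilities. Either the group is a Coxeter group acting on a
convex cone, or it has finite index in the integral orthogonal group.
Outside signature $(2,2)$, the same holds for every irreducible integral
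group which is generated by finitely many pairwise non-diverging mirrors
and contains two parallel mirrors. We deduce an algorithm that distinguishes
the two cases, and criteria for the arithmeticity of monodromy groups,
including orthogonal hypergeometric groups.}
\end{center}

\section*{Introduction}

\noindent{\bf 1. }
Given a polyhedron, one wants to know whether the reflections in its facets
generate a discrete group, and which group it is. Schwarz \cite{Sch} answered
this for spherical triangles. Felikson treated hyperbolic simplices \cite{F1}
and spherical simplices \cite{F2}, and Felikson and Tumarkin \cite{FT}
treated Euclidean ones. In these geometries a discrete reflection group is
automatically a Coxeter group.

It is noted at the end of \cite{F2} that for the angles
$\frac{\pi}{2},\frac{\pi}{3},\frac{2\pi}{3}$ discreteness comes for free.
Any graph with signs on its edges prescribes such angles. However, the
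corresponding quadratic form usually has signature $(p,q)$ with $q\ge 2$.
Then the mirrors do not separate the symmetric space, and there need not be
any chamber. The group is still discrete, since it lies in the orthogonal
group $O(L)$ of a lattice. The first question about it is whether it is
{\bf arithmetic} (of finite index in $O(L)$) or {\bf thin} (Zariski dense and
of infinite index). This is the question raised by Sarnak \cite{Sar} for
monodromy groups, many of which are given precisely as groups generated by
reflections.

\vspace{10pt}
\noindent{\bf 2. }
We answer it for all signed graphs, and for a larger class of diagrams.
Let $B$ be a finite indecomposable set of vectors of square $2$, with products
in $\{0,\pm1,\pm2\}$, spanning a nondegenerate space of signature other than
$(2,2)$. The last condition is automatic if the products of distinct vectors
lie in $\{0,\pm1\}$. Let $W$ be the group generated by the reflections in
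these vectors. In Section~4 we prove the following.

\begin{itemize}
\item
Either $W$ is a Coxeter group with a fundamental chamber in a convex cone, or
$W$ is an arithmetic group of real rank at least two (Theorem~\ref{equal}).
\item
The same alternative holds for vectors of different lengths, and so for the
angles $\frac{\pi}{4}$ and $\frac{\pi}{6}$, provided that $W$ preserves a
lattice and has two parallel mirrors (Theorem~\ref{main}).
\item
If $B$ is a basis and all eigenvalues of the product of its reflections have
modulus one, then $W$ is finite or arithmetic (Corollary~\ref{spectral}).
\item
For $q\ge2$ there is an algorithm deciding whether $W$ is thin
(Corollary~\ref{algorithm}).
\end{itemize}

\noindent
The alternative is false if no bound on the products is imposed.
In Section~5 we apply the method to orthogonal hypergeometric groups of
arbitrary even degree at least six.

\vspace{10pt}
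\noindent{\bf 3. }
The closest earlier result is due to Ebeling \cite{Eb}. He determined the
monodromy group of a symmetric vanishing lattice containing a certain
configuration of six roots, and it is arithmetic. Janssen \cite{Jan} treated
skew-symmetric vanishing lattices. On the thin side, Benoist and de la Harpe
\cite{BdH} proved Zariski density of Coxeter groups. Our theorem needs no special
configuration, and shows that nothing lies between these two kinds of examples.

The proof starts from the fact that a minimal indefinite subdiagram describes
a hyperbolic simplex of finite volume, and so generates a lattice of rank one.
In Section~2 we show that if the hyperplane orthogonal to a cusp cuts the
light cone of such a lattice, then the group is arithmetic. The last step there
is the criterion by unipotent subgroups due to Raghunathan, Venkataramana,
Oh, and Benoist and Miquel (see \cite{BM}). The idea of enlarging an arithmetic
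subgroup by unipotent elements also occurs in \cite{CV,Ven}.
In Section~3 we show that if no light cone is cut, then there is an invariant
convex cone. The principle that connectedness at infinity gives convexity is
familiar for Anosov groups \cite{DGK}, but our groups contain unipotent
elements and need a different argument.

\section{Preliminaries}

\noindent{\bf Roots and mirrors.}
Let $L$ be a lattice of rank $n$ with a nondegenerate integral symmetric form
of signature $(p,q)$, and let $V=L\otimes\R$. A nonzero vector $y$ is
{\bf spacelike}, {\bf null} or {\bf timelike} if $(y,y)$ is positive, zero or
negative, and {\bf causal} in the last two cases. A subspace of signature
$(m,1)$, $m\ge2$, is called {\bf Lorentzian}. Its causal vectors form two convex
{\bf halves}, and vectors of the same half have non-positive product.
All projections are orthogonal.

For a spacelike vector $a$ put $s_a(y)=y-\frac{2(y,a)}{(a,a)}a$.
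A {\bf root} of a group $\Gamma\subset O(L)$ is a rational spacelike vector
$a$ with $s_a\in\Gamma$, and $a^\perp$ is its {\bf mirror}. The mirrors of $a$
and $b$ {\bf intersect}, are {\bf parallel} or {\bf diverge} if the span of
$a,b$ is positive definite, degenerate or indefinite, respectively.

For a set $B$ of roots, $V_B$ is its span and $W_B$ is the group generated by
its reflections. The set is {\bf indecomposable} if it is not a union of two
nonempty orthogonal subsets, and {\bf indefinite} if $V_B$ is not positive
semidefinite. It is {\bf admissible} if it is finite and indecomposable and no
two of its mirrors diverge.

\vspace{6pt}
\noindent{\bf Eichler transformations.}
For a null vector $x$ and $t\in x^\perp$ put
\begin{equation}\label{E}
E_{x,t}(y)=y+(y,x)t-(y,t)x-\tfrac12(t,t)(y,x)x .
\end{equation}
These maps form the unipotent radical of the stabilizer of $\R x$ in $SO(V)$.
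We have $E_{x,t}E_{x,t'}=E_{x,t+t'}$, $gE_{x,t}g^{-1}=E_{gx,gt}$, and
\begin{equation}\label{lim}
k^{-2}E_{x,t}^k(y)\longrightarrow-\tfrac12(t,t)(y,x)\,x
\qquad(|k|\to\infty).
\end{equation}
The roots of two parallel mirrors can be written as $a$ and $a+\delta$, where
$\delta$ is null and $(a,\delta)=0$. Then
$s_as_{a+\delta}=E_{\delta,\,2a/(a,a)}$.

\vspace{6pt}
\noindent{\bf Full subspaces.}
For a nondegenerate rational subspace $U$ we let $SO(U)$ act trivially on
$U^\perp$, and put $SO(U)_\Z=SO(U)\cap O(L)$. We call $U$ {\bf full} for
$\Gamma$ if $U$ is indefinite, $\dim U\ge3$, and $\Gamma\cap SO(U)$ has finite
index in $SO(U)_\Z$. We say that $U$ has {\bf higher rank} if $\dim U\ge5$ and
both its indices of inertia are at least two. A subgroup of $O(L)$ is called
Zariski dense if its Zariski closure contains $SO(V)$.

\vspace{6pt}
\noindent{\bf Known results.}
A {\bf proper cone} is a nonzero closed convex cone containing no line.
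We use the following facts.

\begin{itemize}
\item[(A)]
If $U$ is rational, nondegenerate and indefinite, and $\dim U\ge3$, then
$SO(U)_\Z$ is a lattice in $SO(U)$, and its subgroups of finite index are
Zariski dense in $SO(U)$ (Borel and Harish-Chandra, Borel; see \cite{PR}).
\item[(B)]
Let $U$ have higher rank. If a discrete Zariski dense subgroup of $SO(U)$
contains a lattice of the unipotent radical of the stabilizer of a null line,
then it is a lattice in $SO(U)$ \cite{BM}.
\item[(C)]
Let $n\ge5$ and let $\Gamma\subset O(L)$ be finitely generated and Zariski
dense. For almost all primes $\ell$ the image of $\Gamma$ contains the
commutator subgroup of $O(L/\ell L)$ \cite{MVW}. In particular, it is
transitive on the nonzero null vectors of $L/\ell L$.
\item[(D)]
A group generated by finitely many involutions whose pairwise products have
finite order fixes a point of every tree on which it acts \cite[I.6.5]{Ser}.
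If it is infinite, it has one end, by Stallings' theorem \cite{Sta}.
\item[(E)]
Let a discrete reflection group preserve a proper cone with nonempty interior.
Then the mirrors cut the interior into chambers, each chamber is a fundamental
domain, and the reflections in its walls are Coxeter generators. Conversely,
let finitely many roots of $O(L)$ lie in an open half-space and have pairwise
non-positive products. Then they generate a Coxeter group preserving a convex
cone (the Tits cone), which is all of $V$ only if the group is finite.
See \cite{Vin} and \cite[Chapter~10]{Dav}.
\end{itemize}

\begin{lemma}\label{simplex}
Let $M$ be a minimal indefinite set of roots of $\Gamma$, no two of whose
mirrors diverge. Then $M$ is a basis of $V_M$, and $V_M$ is Lorentzian.
The group $W_M$ is a lattice in $O(V_M)$, so $V_M$ is full for $\Gamma$.
\end{lemma}

\begin{proof}
If the Gram matrix of $M$ were singular, one vector could be deleted without
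changing the number of negative eigenvalues. Hence it is nonsingular.
Its proper principal submatrices are semidefinite, so it has exactly one
negative eigenvalue. Since no mirrors diverge, $|M|\ge3$.

For $b\in M$, the line of $V_M$ orthogonal to $M\setminus\{b\}$ is causal.
Choose generators of these lines in the same half. They are the vertices of a
hyperbolic simplex of finite volume, bounded by the mirrors of $M$.
The group $W_M$ is discrete. In any of its orbits in hyperbolic space,
a point nearest to a fixed interior point of the simplex lies in the simplex;
otherwise a reflection would bring it nearer. So $W_M$ has finite covolume.
\end{proof}

The next lemma is of a standard kind; compare \cite{BdH}.

\begin{lemma}\label{dense}
Suppose that $\Gamma$ has a full subspace $\Lambda$ and an indecomposable set
$B$ of roots spanning $V$. Then $\Gamma$ is Zariski dense.
\end{lemma}

\begin{proof}
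Identify $\mathfrak{so}(V)$ with $\bigwedge^2V$ by
$(y\wedge z)v=(v,y)z-(v,z)y$. Let $\mathfrak g$ be the Lie algebra of the
Zariski closure. By (A) there is a maximal subspace $U\supset\Lambda$ with
$\bigwedge^2U\subset\mathfrak g$.

Let $a\in B$ and $(a,y)\ne0$ for some $y\in U$. Applying $s_a$ to $y\wedge z$
shows that $a\wedge z\in\mathfrak g$ for all $z\in U\cap a^\perp$.
Choose $z\in\Lambda\cap a^\perp$ with $(z,z)\ne0$, and change $y$ by a multiple
of $z$ so that $(y,z)=0$. Then $[z\wedge y,a\wedge z]=(z,z)\,a\wedge y$.
Hence $a\wedge U\subset\mathfrak g$, and $a\in U$ by maximality.

Thus each root of $B$ lies in $U$ or in $U^\perp$, and not all lie in
$U^\perp$. Since $B$ is indecomposable, $U=V$.
\end{proof}

\begin{lemma}\label{parallel}
If $B$ is an indefinite set of roots of square $2$ with products in
$\{0,\pm1,\pm2\}$, then $W_B$ has two parallel mirrors.
\end{lemma}

\begin{proof}
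We begin with an argument from Ovsienko's theory of critical quadratic forms.
Let $M\subset B$ be minimal indefinite. Choose a nonzero integral combination
$z=\sum_{b\in M}z_bb$ with $(z,z)\le0$ and $\sum|z_b|$ minimal. Changing signs
of roots, assume that all $z_b\ge0$, and put $A=\{b:z_b>0\}$.
For $b\in A$ we have $(z-b,z-b)\ge2$, that is, $2(z,b)\le(z,z)$.
Hence $2(z,z)\le(z,z)\sum z_b$. If $(z,z)<0$, this gives $\sum z_b\le2$, which
is impossible as no mirrors diverge. So $(z,z)=0$, and then $(z,b)=0$ for all
$b\in A$. Since $V_M$ is Lorentzian, $V_A$ is semidefinite with radical $\R z$.

The group $W_A$ acts on $V_A/\R z$ through a finite group. If it had no
parallel mirrors, the set $W_AA$ would therefore be finite, and $W_A$ would act
on $V_A$ through a finite group. Then $\R z$ would have an invariant
complement in $V_A$. Being invariant under the reflections, this complement
would contain $A$, a contradiction.
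\end{proof}

\section{Groups of finite index}

In Sections 2 and 3 we assume that $n\ge5$, and that $\Gamma\subset O(L)$ is a
finitely generated Zariski dense group with two parallel mirrors. Fix
$E_{\delta,\tau}\in\Gamma$ with $\delta\in L$, $\tau$ rational and
$(\tau,\tau)>0$. The vectors of the orbit $X=\Gamma\delta$ are called
{\bf cusps}.

For a rational null vector $x$, let $T_x$ be the set of rational
$t\in x^\perp$ such that $E_{x,kt}\in\Gamma$ for some integer $k\ge1$. It is a
vector space over $\Q$, invariant under the stabilizer of $x$ in $\Gamma$.
We write $N\subset T_x$ if the rational points of a rational subspace $N$ lie
in $T_x$.

\begin{lemma}\label{seed}
Let $N\subset T_x$ be nondegenerate and indefinite, with $\dim N\ge3$.
Then $\Gamma$ has a full subspace of higher rank and of dimension $\dim N+2$.
\end{lemma}

\begin{proof}
The roots of $\Gamma$ span $V$ by irreducibility. Choose a root $a$ with
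$(a,x)\ne0$, and put $U=N+\R x+\R a$. The orthogonal complement of $N$ in $U$
is a plane of signature $(1,1)$, so $U$ is nondegenerate and has higher rank.

The maps $E_{x,t}$, $t\in N$, form the unipotent radical attached to $x$ in
$SO(U)$, and $\Gamma$ contains a lattice of this radical. The reflection $s_a$
preserves $U$, so the same is true for $s_ax$. Since $(x,s_ax)\ne0$, the two
radicals are opposite, and the two lattices generate a Zariski dense subgroup
of $SO(U)$. By (B), $\Gamma\cap SO(U)$ is a lattice. Hence it has finite index
in $SO(U)_\Z$.
\end{proof}

Let $Z$ be the variety of pairs $x,t\in V\otimes\C$ with $x$ null,
$(x,t)=0$ and $(t,t)=(\tau,\tau)$. By Witt's theorem it is homogeneous under
$SO(V\otimes\C)$. So it is irreducible, and every orbit of a subgroup of finite
index in $\Gamma$ is Zariski dense in it. In particular, given finitely many
nonzero linear forms, there is a cusp at which none of them vanishes.

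\vspace{6pt}
\noindent{\bf Definition.}
Let $U\ne V$ be a full subspace. For a pair $x,t$ in $Z$, let $u$ be the
projection of $x$ to $U$, and put $U_0=U\cap u^\perp$. The pair is
{\bf generic} if
\begin{itemize}
\item[1.] $(u,u)\ne0$, so that $U_0$ is nondegenerate;
\item[2.] the projection $t_0$ of $t$ to $U_0$ is nonzero;
\item[3.] in the case $\dim U=3$, also $(t-t_0,t-t_0)\ne0$.
\end{itemize}
Generic pairs form a nonempty Zariski open set. Indeed, the first condition
holds for $x=u+v$, where $u\in U\otimes\C$ and $v\in U^\perp\otimes\C$ have
opposite nonzero squares. For this $x$ the second condition holds when $t$ lies
in $U_0$. The third holds when $t$ is orthogonal to $U$ and $v$, which is
possible since $n\ge5$. As $Z$ is irreducible, the three conditions can be
satisfied together.

\begin{lemma}\label{choice}
Let $U\ne V$ be full. Suppose that $U$ has higher rank, or that $U$ is
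Lorentzian and some cusp has spacelike projection to $U$. Then the
$\Gamma$-orbit of the pair $\delta,\tau$ contains a generic pair for which
$\Gamma\cap SO(U_0)$ acts on $U_0$ irreducibly over $\Q$.
\end{lemma}

\begin{proof}
For any generic pair of the orbit, $\Gamma\cap SO(U_0)$ has finite index in
$SO(U_0)_\Z$. By (A), it acts irreducibly if $U_0$ is indefinite and
$\dim U_0\ge3$. If $U$ has higher rank, any generic pair will do.

Let $U$ be Lorentzian, and let $x_0=\gamma\delta$ have spacelike projection.
Put $E=\gamma E_{\delta,\tau}\gamma^{-1}$. Choose a generic pair $y,s$ in the
orbit with $(y,x_0)\ne0$. The pair $E^ky,E^ks$ depends polynomially on $k$, so
it is generic for all large $k$. By \eqref{lim}, the projection $u$ of $E^ky$
is spacelike for large $k$, and then $U_0$ is indefinite.
This settles the case $\dim U\ge4$.

Let $\dim U=3$, and let $d$ be the determinant of the form in a rational basis
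of $U$. It suffices to arrange that $-d\,(u,u)$ is not a rational square.
In that case the indefinite plane $U_0$ has no rational null vector. By Pell's
equation $SO(U_0)_\Z$ has an element of infinite order, and no nontrivial power
of this element preserves a rational line of $U_0$.

Take a large prime $\ell$. Modulo $\ell$, choose a vector $\bar u$ of $U$ such
that $-d\,(\bar u,\bar u)$ is a non-residue. Since $\dim U^\perp\ge2$, there is
a vector $\bar v$ of $U^\perp$ with the opposite square. By (C), some cusp
reduces to $\bar u+\bar v$. The congruence subgroup of $\Gamma$ of level $\ell$
has Zariski dense orbits in $Z$, so we may choose the pair $y,s$ above with
$y\equiv\bar u+\bar v$. Now take $k$ large and divisible by the order of $E$
modulo $\ell$.
\end{proof}

\begin{prop}\label{arith}
The group $\Gamma$ has finite index in $O(L)$ in each of the following cases:
\begin{itemize}
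\item[1.] there is a full subspace of higher rank;
\item[2.] some cusp has spacelike projection to a full Lorentzian subspace.
\end{itemize}
\end{prop}

\begin{proof}
Let $U$ be the given subspace. If $U=V$, there is nothing to prove.
Otherwise take the pair $x,t$ provided by Lemma~\ref{choice}.
The group $K=\Gamma\cap SO(U_0)$ fixes $x$, because $x$ is orthogonal to $U_0$.
So $K$ preserves $T_x$. Since $t\in T_x$, the vectors
$$gt-t=gt_0-t_0,\qquad g\in K,$$
lie in $T_x\cap U_0$. By irreducibility they are not all zero, and hence
$U_0\subset T_x$.

Put $N=U_0$ if $\dim U\ge4$, and $N=U_0+\R t$ if $\dim U=3$. By the proof of
Lemma~\ref{choice}, $N$ is indefinite, and by genericity it is nondegenerate of
dimension at least three. Lemma~\ref{seed} gives a full subspace of higher rank
whose dimension exceeds $\dim U$. Repeating the argument, we find that $V$ is
full.
\end{proof}

\section{Groups of infinite index}

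Now suppose that $\Gamma$ has infinite index in $O(L)$. Let $\widehat X$ be
the closure of the set of all real multiples of cusps.
Proposition~\ref{arith} gives:
\begin{itemize}
\item[$(*)$]
{\it no vector of $\widehat X$ has spacelike projection to a full Lorentzian
subspace.}
\end{itemize}
Thus for $x\in\widehat X$ the form $(x,\cdot)$ does not change sign on a half
of such a subspace. If it is nonzero at one timelike vector of the subspace,
then it is nonzero at all of them.

For a nonzero vector $o\in V$ put
$$C(o)=\{y\in V:\ (x,y)(x,o)\ge0\ \mbox{ for all }x\in X\}.$$
Clearly, $C(-o)=-C(o)$ and $\gamma C(o)=C(\gamma o)$ for $\gamma\in\Gamma$.

\begin{lemma}\label{cones}
The set $C(o)$ is a proper cone containing $o$, and $C(y)=C(o)$ for every
nonzero $y\in C(o)$. If $o$ is a causal vector of a full Lorentzian subspace,
then $C(o)$ contains the half in which $o$ lies.
\end{lemma}

\begin{proof}
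The set is a closed convex cone containing $o$. If it contains $y$ and $-y$,
then $(x,y)(x,o)=0$ for all cusps $x$, so $y=0$. The last assertion follows
from $(*)$.

Let $0\ne y\in C(o)$ and $z\in C(y)$. Then $(x,z)(x,o)\ge0$ for every cusp $x$
with $(x,y)\ne0$. Let $x=\gamma\delta$ be an arbitrary cusp, and put
$E=\gamma E_{\delta,\tau}\gamma^{-1}$. Choose a cusp $x'$ orthogonal to
neither $x$ nor $y$. The polynomial $(E^kx',y)$ in $k$ is nonzero, so the
inequality holds for the cusps $E^kx'$ with $k$ large. By \eqref{lim} it holds
for $x$. Hence $C(y)\subset C(o)$. Since $o\in C(y)$, the reverse inclusion
also holds.
\end{proof}

The following lemma is the main step. It shows that a neighbouring reflection
does not move the cone of a hyperbolic simplex.

\begin{lemma}\label{step}
Let $M$ be a minimal indefinite set of roots of $\Gamma$, and let $b$ be a root
of $\Gamma$. Suppose that the mirrors of $M\cup\{b\}$ pairwise intersect.
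Then $s_bC(o)=C(o)$ for every timelike $o\in V_M$.
\end{lemma}

\begin{proof}
Put $\Lambda=V_M$. If the projection of $b$ to $\Lambda$ is not timelike, then
$s_b$ fixes a causal vector in the half of $o$, and Lemma~\ref{cones} applies.

Let the projection be timelike. Then $b\notin\Lambda$, the space
$V_1=\Lambda+\R b$ is Lorentzian, and
\begin{equation}\label{disjoint}
\Lambda\cap s_b\Lambda=\Lambda\cap b^\perp\quad\mbox{is positive definite.}
\end{equation}
Call the half of $V_1$ containing $o$ the future. The group
$H=W_{M\cup\{b\}}$ preserves the future and acts trivially on $V_1^\perp$.
All the subspaces $h\Lambda$, $h\in H$, are full.

Suppose that $s_bo\notin C(o)$. Then $(x,o)(x,s_bo)<0$ for some cusp $x$.
The projection $u$ of $x$ to $V_1$ is therefore spacelike. We reach a
contradiction in three steps.

\vspace{4pt}
{\it Step 1. The stabilizer of $x$ in $H$ is infinite.}
By $(*)$, the function $h\mapsto(x,ho)$ has one strict sign on $W_M$ and the
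opposite one on $s_bW_M$. Both sets are infinite, and $H$ has one end by (D).
Hence the Cayley graph of $H$ has infinitely many edges $h,hs$ with
$(x,ho)\ge0>(x,hso)$, where $s$ is one of the generating reflections.
For such an edge, $h^{-1}u$ is orthogonal to a point of the segment $[o,so]$.

These finitely many segments consist of timelike vectors. The vectors of $V_1$
of square $(u,u)$ that are orthogonal to one of their points thus form a
compact set. The vectors $h^{-1}u$ also lie in the projection of $L$ to $V_1$,
which is a lattice. So infinitely many of them coincide, and the stabilizer of
$u$ in $H$ is infinite. It fixes $x$.

\vspace{4pt}
{\it Step 2. There are $x'=\pm x$ and a future null vector $\xi\in V_1$ such
that $(x,\xi)=0$ and $x'+\lambda\xi\in\widehat X$ for all $\lambda>0$.}
Take distinct $g_j\in H$ fixing $x$. Use the Cartan decomposition of the group
$O(V_1)$, which has real rank one. After passing to a subsequence, we have
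$$g_jv=\sigma_j\,\varphi_j(v)\,\xi_j+O(|v|),\qquad v\in V,$$
uniformly in $j$. Here $|\cdot|$ is a fixed norm, $\sigma_j\to+\infty$, the
linear forms $\varphi_j$ tend to $\varphi\ne0$, and the vectors $\xi_j$ tend to
a future null vector $\xi\in V_1$.

Choose a cusp $y$ with $(y,x)\ne0$ and $\varphi(y)\ne0$. Since
$(x,g_jy)=(x,y)$ is bounded, $(x,\xi)=0$. Let $E_{x,t}\in\Gamma$ be conjugate
to $E_{\delta,\tau}$. By \eqref{E}, $E_{x,t}^ky=y+ky'+k^2cx$ for a fixed vector
$y'$ and a number $c\ne0$. Therefore $\widehat X$ contains
$$k^{-2}g_jE_{x,t}^ky=cx+\lambda_j(k)\,\xi_j+O(1/|k|),\qquad
\lambda_j(k)=\sigma_j\Big(\frac{\varphi_j(y')}{k}+\frac{\varphi_j(y)}{k^2}\Big).$$

Let $\varepsilon$ be the sign of $\varphi(y)$. For each large $j$ fix the sign
of $k$ so that $\varepsilon\varphi_j(y')/k\ge0$. As $|k|$ grows,
$\varepsilon\lambda_j(k)$ then decreases to zero, and the ratio of consecutive
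values is at most $(1+1/|k|)^2$. Given $\lambda>0$, take the largest $|k_j|$
with $\varepsilon\lambda_j(k_j)\ge\lambda$. Then $|k_j|\to\infty$ and
$\lambda_j(k_j)\to\varepsilon\lambda$. So
$cx+\varepsilon\lambda\xi\in\widehat X$, and the claim follows by rescaling.

\vspace{4pt}
{\it Step 3. This ray contradicts $(*)$.}
There is $h\in H$ with $(x',ho)>0$, and we claim that it can be chosen with
$\xi\notin h\Lambda$. Suppose that $\xi\in h\Lambda$. Write $s_bo=z_0+z_1$,
where $z_0\in\Lambda$ is future timelike and $z_1$ is orthogonal to $\Lambda$.
The form $z\mapsto(x',hz)$ is positive on some future null ray of $\Lambda$.
Since $W_M$ is a lattice, the orbit $W_Mz_0$ contains a sequence going to
infinity in the direction of this ray. As $W_M$ fixes $z_1$, we get
$(x',hws_bo)>0$ for some $w\in W_M$. By \eqref{disjoint}, the subspaces
$hws_b\Lambda$ and $h\Lambda$ have no common null vector. So we may replace $h$
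by $hws_b$, which proves the claim.

Since $(\xi,ho)<0$, there is $\lambda>0$ with $(x'+\lambda\xi,ho)=0$.
The projection of $x'+\lambda\xi$ to $h\Lambda$ is orthogonal to a timelike
vector. By Step~2 and $(*)$, it is zero. The vector $x'+\lambda\xi$ is also
orthogonal to $\xi$, and $h\Lambda+\R\xi=V_1$. Hence $\pm u=-\lambda\xi$.
This is impossible, since $u$ is spacelike.
\end{proof}

\begin{prop}\label{convex}
Let $\Gamma$ have infinite index, and let $B$ be an indefinite admissible set
of roots of $\Gamma$. Then $W_B$ preserves a cone $C(o)$ which contains a half
of $V_M$ for every minimal indefinite $M\subset B$.
\end{prop}

\begin{proof}
If the mirrors of $B$ pairwise intersect, choose one minimal indefinite subset
and a timelike vector $o$ in its span. By Lemma~\ref{step}, $C(o)$ is invariant.

Otherwise let $a,a'\in B$ have parallel mirrors, and let $o$ be a rational null
vector of their plane. Take $b\in B$. If $(b,o)=0$, then $s_bo=o$.
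If $(b,o)\ne0$, then $\{a,a',b\}$ is minimal indefinite. Its span is full by
Lemma~\ref{simplex}, and $o$ and $s_bo$ lie in the same half of it.
In both cases $s_bC(o)=C(o)$.

The vector $o$ is not orthogonal to all of $B$. In the first case this is
clear. In the second case, suppose the contrary. Then $W_B$ fixes $o$ and
preserves $T_o$. As $a\in T_o$ and $B$ is indecomposable, $B\subset T_o$.
So $T_o$ contains a Lorentzian subspace, and $\Gamma$ has finite index by
Lemma~\ref{seed} and Proposition~\ref{arith}, a contradiction.

It follows that the invariant subspace spanned by $C(o)$ contains a root of
$B$, and hence all of $B$. Given $M$, we can thus choose $y\in C(o)$ with
nonzero projection to $V_M$. The lattice $W_M$ contains a hyperbolic element
$w$ whose repelling null eigenvector is not orthogonal to $y$. The vectors
$w^ky/|w^ky|$ tend to a null vector of $V_M$, which therefore lies in $C(o)$.
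It remains to apply Lemma~\ref{cones}.
\end{proof}

\section{Simplices generating Coxeter groups or arithmetic groups}

For $q=0$ the group $W_B$ is finite. For $q=1$ it preserves each half of $V$,
and is a hyperbolic Coxeter group. The following theorem deals with $q\ge2$.

\begin{theorem}\label{main}
Let $n\ge5$ and $q\ge2$. Let $B$ be an admissible set of roots of $O(L)$
spanning $V$. Suppose that $W=W_B$ has two parallel mirrors, and let $\delta$
be a null vector in the plane of their roots. Then exactly one of the following
holds.
\begin{itemize}
\item[1.]
$(\delta,w\delta)\le0$ for all $w\in W$. The group $W$ is thin. It preserves a
proper cone, and is a Coxeter group with a fundamental chamber in the interior
of this cone.
\item[2.]
$(\delta,w\delta)>0$ for some $w\in W$. The group $W$ has finite index in
$O(L)$ and preserves no proper cone.
\end{itemize}
\end{theorem}

\begin{proof}
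We may take $\delta\in L$. By Lemmas~\ref{simplex} and~\ref{dense}, $W$ is
Zariski dense. In particular it is irreducible, so an invariant proper cone $C$
has nonempty interior and contains a vector $y$ with $(y,\delta)\ne0$.

Suppose that $W$ has infinite index. Proposition~\ref{convex}, applied to
$\Gamma=W$, gives such a cone $C$, and (E) gives the chamber. By \eqref{lim},
$C$ contains $\varepsilon\delta$ for some sign $\varepsilon$. Applying
\eqref{lim} to $\varepsilon w\delta\in C$, we find that
$-(w\delta,\delta)\,\varepsilon\delta\in C$. Since $C$ contains no line,
$(w\delta,\delta)\le0$.

Suppose that $W$ has finite index. Then $T_\delta$ consists of all rational
vectors of $\delta^\perp$. We have $p\ge2$ by Lemma~\ref{simplex}, and $q\ge2$,
so $T_\delta$ contains both spacelike and timelike vectors. By \eqref{lim}, an
invariant proper cone would contain both $\delta$ and $-\delta$. So there is
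none. If $(\delta,w\delta)\le0$ for all $w$, then the closed convex cone
generated by $W\delta$ lies in a half-space, and is proper by irreducibility.
This is a contradiction.
\end{proof}

\begin{theorem}\label{equal}
Let $B$ be a finite indecomposable set of vectors of square $2$, with products
in $\{0,\pm1,\pm2\}$, spanning a nondegenerate real space of signature
$(p,q)\ne(2,2)$. Then exactly one of the following holds:
\begin{itemize}
\item[1.] $W_B$ is a finite Coxeter group;
\item[2.] $W_B$ is an infinite Coxeter group with a fundamental chamber in the
interior of an invariant proper cone;
\item[3.] $p,q\ge2$, and $W_B$ has finite index in $O(\Z B)$.
\end{itemize}
If all angles between distinct vectors of $B$ are
$\frac{\pi}{2},\frac{\pi}{3}$ or $\frac{2\pi}{3}$, then the signature $(2,2)$
does not occur, and in the first two cases the Coxeter diagram has only
simple edges.
\end{theorem}

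\begin{proof}
The group $L=\Z B$ is a lattice, since it lies in the dual of the lattice
generated by a basis chosen from $B$. If $q\le1$, we are in one of the first
two cases. If $q\ge2$, then $p\ge2$ by Lemma~\ref{simplex}, so $n\ge5$.
Now apply Lemma~\ref{parallel} and Theorem~\ref{main}.

Let the products of distinct vectors lie in $\{0,\pm1\}$. Any three vectors
then have a semidefinite Gram matrix. So a minimal indefinite subset has at
least four elements, and $p\ge3$ whenever $q>0$. Every reflection of the
Coxeter group $W_B$ is conjugate to one coming from $B$, as one sees in the
abelianization. So the walls of the chamber have roots of square $2$ in $L$,
and the Coxeter exponents are $2$, $3$ or $\infty$. An exponent $\infty$ would
make $W_B$ a nontrivial amalgamated product, contrary to (D).
\end{proof}

\begin{cor}\label{spectral}
In Theorem~\ref{equal}, suppose that the spectral radius of some element of
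$W_B$ is not one of its eigenvalues. Then $W_B$ is finite or arithmetic.
This applies whenever $B=\{b_1,\dots,b_n\}$ is a basis and all eigenvalues of
$s_{b_1}\cdots s_{b_n}$ have modulus one.
\end{cor}

\begin{proof}
By the Perron--Frobenius theorem, the spectral radius of a map preserving a
proper cone with nonempty interior is an eigenvalue. This excludes the second
case. If $B$ is a basis, a vector fixed by $s_{b_1}\cdots s_{b_n}$ is
orthogonal to $b_n$, then to $b_{n-1}$, and so on. Hence $1$ is not an
eigenvalue of this product.
\end{proof}

For a distinguished basis of vanishing cycles, this product is the classical
monodromy. So, for nondegenerate symmetric intersection forms as in
Theorem~\ref{equal}, quasi-unipotence of the classical monodromy alone forces
the monodromy group to be finite or arithmetic.

\begin{cor}\label{algorithm}
There is an algorithm which decides whether a group satisfying the hypotheses
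of Theorem~\ref{main} is thin or arithmetic.
\end{cor}

\begin{proof}
Find two parallel mirrors by enumeration, and then run two searches. The first
looks for $w$ with $(\delta,w\delta)>0$. The second looks for finitely many
roots of $W$, lying in an open half-space and having pairwise non-positive
products, together with expressions of the given generators as words in their
reflections. By Theorem~\ref{main} and (E), the first search stops exactly when
$W$ is arithmetic, and the second exactly when $W$ is thin.
\end{proof}

\noindent{\bf Example.}
Take a basis $a_1,a_2,a_3,a'_1,a'_2,a'_3$ of vectors of square $2$. Let
$(a_i,a_j)=(a'_i,a'_j)=-1$ for $i\ne j$, let $(a_1,a'_1)=-1$ and
$(a_2,a'_2)=1$, and let the other products vanish. The signature is $(4,2)$.
Both $\delta=\sum a_i$ and $\delta'=\sum a'_i$ come from pairs of parallel
mirrors, and $E_{\delta,a_1}^k\delta'=\delta'+k\delta$ for all $k\in\Z$.
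An invariant proper cone would contain $\delta'$ or $-\delta'$, and hence the
line $\R\delta$. So this simplex generates an arithmetic group.

\vspace{8pt}
\noindent{\bf Remark.}
Some bound on the products is necessary in Theorem~\ref{equal}.
Let $n\ge5$, and take a basis with $(b_i,b_i)=2$ and $(b_i,b_j)=\pm N$ for
$i\ne j$, the sign being positive for $i,j\le3$. For large $N$, the reflection
$s_{b_j}$ maps a small neighbourhood of each direction $\R b_i$, $i\ne j$,
into that of $\R b_j$. By the ping-pong lemma $W_B$ is a free product of groups
of order two. It contains no $\Z^2$, so it is not arithmetic. It preserves no
proper cone either, since the dominant eigenvalue of $s_{b_1}s_{b_2}s_{b_3}$ is
asymptotic to $-N^3$.

\section{Hypergeometric groups}

Let $f$ and $g$ be coprime products of cyclotomic polynomials, of even degree
$n\ge6$, with $f(0)=1$ and $g(0)=-1$. The {\bf hypergeometric group}
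$\Gamma(f,g)$ is generated by their companion matrices $A$ and $A'$.
By Beukers and Heckman \cite{BH}, it is irreducible and preserves a
nondegenerate symmetric form, and $A'=As_v$ for a reflection $s_v$.
The vectors $v,Av,\dots,A^{n-1}v$ form a basis. Normalize the form by
$(v,v)=2$, and put $c_k=(v,A^kv)$. Expanding $\det(z-As_v)$ gives
$$\frac{g(z)}{f(z)}=1+\frac{c_1}{z}+\frac{c_2}{z^2}+\cdots .$$
So the numbers $c_k$ are integers, and $\Gamma(f,g)\subset O(L)$ for
$L=\Z[A]v$.

If the form is positive definite, the group is finite. Otherwise let $m$ be the
least number for which the matrix $(c_{|i-j|})_{0\le i,j\le m}$ is not positive
semidefinite. The next theorem is an orthogonal counterpart of the criterion of
Singh and Venkataramana \cite{SV} for symplectic groups. Families of arithmetic
orthogonal examples were found in \cite{Ven}, and thin ones in \cite{FMS}.

\begin{theorem}\label{hyper}
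Suppose that the form is indefinite. Then $\Gamma(f,g)$ is arithmetic in each
of the following cases:
\begin{itemize}
\item[1.] $c_1\ne0$, $|c_m|\le2$ and $|c_{m+1}|\le2$;
\item[2.] $|c_1|=2$ and $-2\le c_2\le1$.
\end{itemize}
\end{theorem}

\begin{proof}
In the second case the Gram determinant of $v,Av,A^2v$ is $-2(c_2-2)^2<0$, so
$m=2$. We always have $|c_k|\le2$ for $k<m$. Hence in both cases
$\{v,\dots,A^mv\}$ is admissible and indefinite. Let $M$ be a minimal
indefinite subset of it. The basis $v,\dots,A^{n-1}v$ is indecomposable, since
$c_1\ne0$. By Lemmas~\ref{simplex}--\ref{parallel}, the group $\Gamma(f,g)$
satisfies the assumptions of Section~2. Suppose that it has infinite index.

In the first case $B=\{v,\dots,A^{m+1}v\}$ is admissible and contains both $M$
and $AM$. The cone $C$ of Proposition~\ref{convex} contains a half of $V_M$ and
a half of $AV_M$. By Lemma~\ref{cones}, $AC=\pm C$.

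In the second case $M=\{v,Av,A^2v\}$. Put $o=v-\frac{c_1}{2}Av$. Both $o$ and
$Ao$ are null vectors of $V_M$, so again $AC=\pm C$ for $C=C(o)$.

Thus $A$ or $-A$ preserves a proper cone, and $f$ has a real root.
This root is $1$ or $-1$. But $g$ has even degree and $g(0)=-1$, so $g$
vanishes at both $1$ and $-1$. This contradicts the coprimality of $f$ and $g$.
\end{proof}

For instance, let $f=1+z+\dots+z^n$. Then $c_1,\dots,c_n$ are the differences
of consecutive coefficients of $g$. If they are at most $2$ in absolute value
and $c_1\ne0$, the group is finite or arithmetic.

\vspace{8pt}
\noindent{\bf Remark.}
Two classes of admissible sets are not covered by our results. The first is
signature $(2,2)$, where the orthogonal group is not simple. The second
consists of sets with $q\ge2$ whose group has no parallel mirrors at all.
By Lemma~\ref{parallel}, this requires roots of different lengths.
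Does the alternative of Theorem~\ref{main} still hold for them?

\end{document}
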